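\documentclass[prd,aps,amsfonts,eqsecnum,nofootinbib,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Stability of anomalous hydrodynamics with triangular point group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the anomalous hydrodynamics of a vector charge with triangular point group in $2+1$ dimensions from microscopic Markov chains, with no small parameter in the rates. For any locally ergodic, finite-range chain with product steady states, we prove that this hydrodynamics holds if and only if two static couplings vanish. When they do, fluctuations are Gaussian and sound is damped at the rate $k^2(D_0\pm D'\cos3\theta)$, with finite coefficients and no logarithms. The chain introduced by Qi, Guo and Lucas is of this kind, and we compute its sound velocity exactly. The derivation extends to any number of charges and any point group.
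\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Effective field theory has greatly enlarged the list of known fluids. Anomalies \cite{SS}, discrete rotational symmetry \cite{FCL,HL} and broken time reversal \cite{GGL} each change which terms may appear in a constitutive relation. A striking example is due to Qi, Guo and Lucas \cite{QGL}. They found that a vector charge with the symmetry of an equilateral triangle can propagate ballistically, and traced this to a chiral anomaly. Their evidence that a microscopic system belongs to this universality class was numerical. They also noted a marginal nonlinearity, whose effect they left open. This is a real concern, since nonlinearities destroy linear hydrodynamics in ordinary two-dimensional fluids \cite{FNS} and on chiral edges \cite{DG}.

A separate literature asks when hydrodynamics can be proved for a driven lattice gas. In $d\ge3$, Landim and Yau \cite{LY} established a fluctuation-dissipation equation for asymmetric exclusion. Gaussian diffusive fluctuations followed \cite{CLO}, also for a model with sound modes \cite{BEM}. In $d=2$, the known scaling limits with a fixed nonzero drift are superdiffusive \cite{CMT,CKM,Moulard}, and the viscosity of a momentum-conserving gas is known to diverge \cite{LRY}. The closest result on the diffusive side is due to Quastel and Valk\'o \cite{QV}. For one-component exclusion models at an inflection point of the flux, they proved that the Laplace-transformed diffusivity stays bounded. That bound does not identify the correlation function. Moreover, a single drift can be removed by a boost, while the velocity matrices of the triangular fluid do not commute.

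This paper determines when a Markov chain with product steady states obeys the hydrodynamics of Ref.~\cite{QGL}. After fixing notation in Section~\ref{sec:review}, we show in Section~\ref{sec:stable} that a two-dimensional chain whose flux has no quadratic term is described by linear fluctuating hydrodynamics, uniformly in time. The number of charges, the local states and the gates are arbitrary. We know of no earlier derivation of damped sound with finite viscosity from a two-dimensional lattice gas at fixed rates. In Section~\ref{sec:unstable} we prove the converse for the triangular point group: any quadratic term, including the one noted in Ref.~\cite{QGL}, destroys the diffusive fixed point. Section~\ref{sec:chains} applies the criterion to the chain of Ref.~\cite{QGL} and to two others.

The main step, given in Appendix~\ref{app}, is a fluctuation-dissipation equation in $d=2$. We borrow from Ref.~\cite{LY} the goal of the argument and the idea of comparing with free particles. The use of a cutoff in the degree comes from the graded sector method \cite{SVY,HTV}. The new ingredients are a grading suited to arbitrary gates, a three-body inequality whose constant is linear in the grade, and an energy identity for the non-commuting ballistic term.

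\section{Review of lattice gas framework}\label{sec:review}

Let $x\in\mathbb Z^2$ label the cells of a Bravais lattice with basis $\be_1,\be_2$. We write $\tau_x$ for translation by $x$, and set $k_j=k\cdot\be_j$ and $\nabla_j=1-\tau_{-\be_j}$. Repeated indices are summed. Each cell holds a variable $\eta_x$ in a finite set $\Omega$, with charge $q_x=q(\eta_x)\in\mathbb R^m$. The charges lie in a translate of a lattice. They are normalized to have zero mean and unit covariance in a translation-invariant product measure $\nu$ with strictly positive weights. Tilting each factor of $\nu$ by $\ee^{\mu\cdot q}$ gives an expectation $\av{\cdot}_\rho$ with density
\begin{equation}\label{rho}
\rho_a=\mu_a+\tfrac12\kappa_{abc}\mu_b\mu_c+\cdots,\qquad \kappa_{abc}=\av{q^aq^bq^c}_0 .
\end{equation}
Let $\cC_p$ be the space of local functions with $\av f_\rho=O(|\rho|^p)$, and let $Q_B=\sum_{x\in B}q_x$.

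The generator is $L=\sum_x\tau_xG\tau_{-x}$. The gate $G$ is a Markov generator on the configurations of a fixed box $\Lambda$, and it conserves $Q_\Lambda$. Several kinds of gate can be added into one. We assume throughout:
\begin{itemize}
\item[(S)] The tilted measures are stationary.
\item[(E)] For each finite $B$ there is a finite $B'$ such that any two configurations which agree outside $B$, and have equal $Q_B$, are connected by allowed moves (or their reverses) inside $B'$.
\end{itemize}

Since $\sum_yGq_y=0$, there are local currents with
\begin{equation}\label{cont}
Lq_0=-\nabla_jJ^j,\qquad \cJ^j(\rho):=\av{J^j}_\rho=\sum_{y\in\Lambda}y_j\av{Gq_y}_\rho .
\end{equation}
The flux $\cJ$ is a static quantity. We expand it as
\begin{equation}
\cJ^j_a(\rho)=\cJ^j_a(0)+V^j_{ab}\rho_b+\tfrac12H^j_{a,bc}\rho_b\rho_c+\cdots,\qquad V(k)=k_jV^j .
\end{equation}
The reversed gate has rates $\tilde G(\eta,\eta')=\nu(\eta')G(\eta',\eta)/\nu(\eta)$ and flux $-\cJ$. By (S), its generator $\tilde L$ is the adjoint of $L$ in every tilted measure. This gives the familiar symmetry \cite{TV}
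\begin{equation}\label{ons}
\frac{\partial\cJ_a^j}{\partial\mu_b}=\sum_xx_j\,\mathrm{Cov}_\rho(q_0^b,Lq_x^a)
=-\sum_xx_j\,\mathrm{Cov}_\rho(q_0^a,\tilde Lq_x^b)=\frac{\partial\cJ_b^j}{\partial\mu_a}.
\end{equation}
In particular $V^j$ is symmetric.

For mean-zero local functions, define $(u,f)_k=\sum_x\ee^{\ii k\cdot x}\av{\overline{\tau_xu}\,f}_0$. On the resulting Hilbert space, $\tau_x$ acts as $\ee^{\ii k\cdot x}$. The standard locality estimates for bounded finite-range rates \cite{Liggett} make $\ee^{tL}$ a contraction semigroup on this space, with the local functions as a core. The correlation function is
\begin{equation}
C_{ab}(k,t)=\sum_x\ee^{-\ii k\cdot x}\av{q_x^a(t)q_0^b(0)}_0=(q_0^b,\ee^{tL}q_0^a)_k .
\end{equation}
We measure errors using the Dirichlet form $\cE_k(u)=-\mathrm{Re}\,(u,Lu)_k$ and the seminorms
\begin{equation}
\|r\|_{-1,k}=\sup\{|(u,r)_k|:\ u\text{ local},\ \cE_k(u)\le1\},\qquad \|r\|_*=\limsup_{k\to0}\|r\|_{-1,k}.
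\end{equation}
If $\dot y=Ly+\xi(t)$ and $y(0)=0$, pairing the equation with $y$ gives the first bound below. The second follows in the same way for $\mathrm{Re}\,z>0$:
\begin{equation}\label{energy}
\|y(t)\|_k^2+\int_0^t\cE_k(y)\,\dd s\le\int_0^t\|\xi\|_{-1,k}^2\,\dd s,\qquad
\|(z-L)^{-1}r\|_k\le\frac{\|r\|_{-1,k}}{\sqrt{\mathrm{Re}\,z}} .
\end{equation}

\section{Theories with no quadratic flux}\label{sec:stable}

\subsection{General framework}

Our first result needs no rotational symmetry.

\begin{theorem}\label{thm1}
Suppose $H=0$. There is a real matrix $D(k)$, quadratic in $k$, with $D+D^{\mathsf T}\ge ck^2$ for some $c>0$, such that
\begin{equation}\label{hydro}
\lim_{k\to0}\ \sup_{t\ge0}\ \big\|C(k,t)-\ee^{-t[\ii V(k)+D(k)]}\big\|=0 .
\end{equation}
The fluctuations are Gaussian in the following sense. Fix $n$ and $T$. For each $\epsilon$, take times $t_1,\dots,t_n\in[0,T/\epsilon^2]$ and functions $\varphi_i\in\ell^2(\mathbb Z^2;\mathbb R^m)$ of norm at most one, with Fourier support in $|k|\le\epsilon$. Then $X=\sum_{i,x}\varphi_i(x)\cdot q_x(t_i)$ obeys $\av{\ee^{\ii X}}_0-\ee^{-\av{X^2}_0/2}\to0$ as $\epsilon\to0$.
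\end{theorem}

The test functions may depend on $\epsilon$, so they can follow an expanding sound front. The hypothesis $H=0$ holds whenever the chain has a charge conjugation symmetry $q\to-q$, since $\cJ$ is then odd.

The theorem rests on the following fluctuation-dissipation equation, proved in Appendix~\ref{app}.

\begin{prop}\label{fd}
(a) If $r\in\cC_3$, then $\sup_k\|r\|_{-1,k}<\infty$. If $f\in\cC_2$, then $\|\nabla_jf\|_*=0$.

(b) Suppose $H=0$. For each $w\in\cC_3$ there are constants $d^l_b$ with $\inf_{f\in\cC_2}\|w+d^l_b\nabla_lq_0^b-Lf\|_*=0$.
\end{prop}

Let us deduce Theorem~\ref{thm1}. When $H=0$, the function $J^j-\cJ^j(0)-V^jq_0$ lies in $\cC_3$. So there are fixed matrices $D^{jl}$ such that, for every $\delta>0$,
\begin{equation}
J^j=\cJ^j(0)+V^jq_0-D^{jl}\nabla_lq_0+Lf^j+r^j,\qquad f^j\in\cC_2,\quad\|r^j\|_*<\delta .
\end{equation}
By (\ref{cont}), the dressed charge $\psi=q_0+\nabla_jf^j$ obeys
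\begin{equation}\label{psi}
L\psi=-M\psi+\xi,\qquad M=V^j\nabla_j-D^{jl}\nabla_j\nabla_l,\qquad \xi=-\nabla_jr^j+M\nabla_jf^j .
\end{equation}
At wave number $k$ we have $M=\ii V(k)+D(k)+O(k^3)$, where $D(k)=k_jk_lD^{jl}+\frac12\sum_jk_j^2V^j$. By part (a), $\|\xi\|_{-1,k}\le C\delta|k|$ for small $k$, with $C$ independent of $\delta$. Both $(\psi^a,\psi^b)_k$ and $(\psi^a,q_0^b)_k$ equal $\delta_{ab}+O(k^2)$.

We first check positivity. Let $u=\alpha_a\psi^a$ for a real unit vector $\alpha$. Part (a) with $r=\nabla_jq_0$ gives $\cE_k(u)\ge c_0k^2$, with $c_0$ independent of $\delta$. Pairing (\ref{psi}) with $u$ gives
\begin{equation}
\alpha\cdot D(k)\alpha\ge\cE_k(u)-C\delta|k|\,\cE_k(u)^{1/2}-O(k^3).
\end{equation}
Taking $\delta$ and then $k$ small shows that $D+D^{\mathsf T}\ge ck^2$. Hence $\|\ee^{-tM}\|\le\ee^{-c'k^2t}$ for small $k$. By Duhamel's formula, $\ee^{-tM}$ differs from $\ee^{-t(\ii V+D)}$ by $O(k)$, uniformly in $t$.

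Now $y=\ee^{tL}\psi-\ee^{-tM}\psi$ solves $\dot y=Ly+\ee^{-tM}\xi$. By (\ref{energy}),
\begin{equation}
\|y(t)\|_k^2\le C\delta^2k^2\int_0^\infty\ee^{-2c'k^2s}\,\dd s\le C\delta^2 .
\end{equation}
Since $\|\psi-q_0\|_k=O(k)$ and $\delta$ is arbitrary, (\ref{hydro}) follows.

Gaussianity follows from a martingale approximation, as in Refs.~\cite{KV,CLO}. Write $u(\varphi)=\sum_x\varphi(x)\cdot\tau_xu$, and define $M'$ by $(Mu)(\varphi)=u(M'\varphi)$. With $\phi_s=\sum_{t_i\ge s}\ee^{-(t_i-s)M'}\varphi_i$, Dynkin's formula and (\ref{psi}) give
\begin{equation}
X=q_0(\phi_0)\big|_{t=0}+\mathcal M+\int\xi(\phi_s)\big|_{t=s}\,\dd s+O_{L^2}(\epsilon),
\end{equation}
where $\mathcal M$ is the final value of a martingale. The variance of the integral is $2\int\av{\xi(\phi_s)\,y_s}_0\,\dd s$, with $y_s=\int_{t>s}\ee^{(t-s)L}\xi(\phi_t)\,\dd t$. Applying (\ref{energy}) at each $|k|\le\epsilon$ bounds it by $C\delta^2T$.

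The Fourier support gives $\|\phi_s\|_\infty\le C\epsilon$, $\|\nabla\phi_s\|_2\le C\epsilon$ and $\|\nabla\phi_s\|_\infty\le C\epsilon^2$. Because charge is conserved, one gate changes $\psi(\phi_s)$ by at most a constant times the nearby values of $|\nabla\phi_s|$. The martingale therefore has jumps of size $O(\epsilon^2)$. The rate of its predictable variation is a sum of local terms, with mean $O(\epsilon^2)$ and variance $O(\sum_x|\nabla\phi_s|^4)=O(\epsilon^6)$. After a time $T/\epsilon^2$, this variation is bounded and is deterministic up to $O(\epsilon)$. By the martingale central limit theorem, $\mathcal M$ is asymptotically Gaussian and independent of the initial state. The first term is asymptotically Gaussian by Lindeberg's theorem. Sending $\delta\to0$ completes the proof.

\subsection{Hydrodynamics with triangular symmetry}

We now take the triangular lattice, with $\be_1=(1,0)$ and $\be_{2,3}=(-1/2,\pm\sqrt3/2)$. Following Ref.~\cite{QGL}, we call the six-element point group $\mathrm D_6$. It moves the cells and permutes $\Omega$. We assume that it preserves $\nu$ and $L$, and that $q$ transforms as a vector. Indices in this subsection are Cartesian.

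Let $\lambda_{ijk}=\frac43\sum_ae_{a,i}e_{a,j}e_{a,k}$ and $\lambda(n)_{ij}=\lambda_{ijk}n_k$. The symmetric square of the vector representation is $\mathbf1\oplus\mathbf2$, so the flux has the form
\begin{equation}\label{flux}
\cJ_{ij}=\cJ_{ij}(0)+v\lambda_{ijk}\rho_k+g_1\big(\rho_i\rho_j-\tfrac12\delta_{ij}\rho^2\big)+g_2\,\delta_{ij}\rho^2+O(\rho^3).
\end{equation}
The $v$ term is the anomalous one. The nonlinearity noted in Ref.~\cite{QGL} comes from $\cJ_{ij}=\alpha\lambda_{ijk}\mu_k$ with $\mu_i=b_1\rho_i+b_2\lambda_{ijk}\rho_j\rho_k+\cdots$, and gives $g_1=2\alpha b_2$. A second nonlinearity, $\cJ_{ij}\propto\partial(\mu^2\mu_j)/\partial\mu_i$, is allowed by (\ref{ons}) even when $b_2=0$.

\begin{theorem}\label{thm2}
For such a chain, (\ref{hydro}) holds for some matrix $D(k)$ quadratic in $k$ if and only if $g_1=g_2=0$. If it holds and $v\ne0$, there are finite constants $D_0>|D'|$ such that, uniformly in $t\ge0$,
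\begin{equation}\label{tri}
C(k,t)=\sum_\pm\frac{1\pm\lambda(\hat k)}2\exp\Big[\mp\ii v|k|t-(D_0\pm D'\cos3\theta)k^2t\Big]+o(1)
\end{equation}
as $k\to0$, where $\hat k=(\cos\theta,\sin\theta)$.
\end{theorem}

Sufficiency is Theorem~\ref{thm1}, and necessity is proved in Section~\ref{sec:unstable}. To obtain (\ref{tri}), let $P_\pm=(1\pm\lambda(\hat k))/2$. The matrix $\ii V+D$ has eigenprojections $P_\pm+O(k)$ and eigenvalues $\pm\ii v|k|+\Gamma_\pm+O(k^3)$, where $\Gamma_\pm=\mathrm{tr}\,P_\pm D(k)\ge ck^2/2$. Dropping these corrections costs $O(k)$, uniformly in $t$. Now $\Gamma_+/k^2$ is a trigonometric polynomial of degree at most three. It is determined by $C$, so it is invariant under $\theta\to\theta+2\pi/3$ and $\theta\to-\theta$. It thus equals $D_0+D'\cos3\theta$. Finally, $\Gamma_-(k)=\Gamma_+(-k)$.

Equation (\ref{tri}) is the Green's function of the effective theory of Ref.~\cite{QGL}. In its notation, $D_0=D_1+(D_2+D_3)/2$ and $|D'|=|D_2-D_3|/2$.

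\subsection{Other velocity tensors}

Ref.~\cite{QGL} argued that any symmetric matrices $V^j$ are allowed in the effective theory. In two dimensions, each such choice is realized by a chain obeying Theorem~\ref{thm1}. Take $\Omega=\{-1,0,1\}^m$ with the uniform measure and $q\propto\eta$. Use one gate that resamples two neighboring cells at fixed total charge. Add a second that swaps the cells $x$ and $x+\be_j$ at the rate $[\Psi^j(q_x)-\Psi^j(q_{x+\be_j})]_+$, where $\Psi^j$ is a quadratic form.

The first gate gives (E). For the second, the difference of outgoing and incoming rates telescopes, which gives (S). Charge conjugation gives $H=0$. The flux is $\mathrm{Cov}_\rho(\Psi^j,q)$, so $V^j_{ab}=\mathrm{Cov}_0(\Psi^j,q^aq^b)$. This is an arbitrary symmetric matrix, because $1$ and the $q^aq^b$ with $a\le b$ are linearly independent.

\section{Instabilities}\label{sec:unstable}

We now prove necessity in Theorem~\ref{thm2}. The trial function is a slowly varying bilinear in the charge that is conserved by the ballistic flow, in the spirit of Ref.~\cite{LRY}. We use only the parts of Appendix~\ref{app} that do not require $H=0$.

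\subsection{Gradients as time derivatives}

For a real symmetric matrix $\Theta$, let $\gamma=\Theta_{ab}H^j_{c,ab}\nabla_jq_0^c$. We claim that
\begin{equation}\label{claim}
\inf_{f\in\cC_2}\|\gamma-Lf\|_*=0 .
\end{equation}
By the Hahn--Banach theorem, it suffices to show $h(\gamma)=0$ for each linear functional $h$ on $\cC_3$ that obeys $|h|\le\|\cdot\|_*$ and vanishes on $L\cC_2$. By Lemma~\ref{lem2} below, $h$ extends to a translation-invariant functional on $\cC_2$.

Subtract its mean from $J^j$. Let $\Phi(x)$ be a finitely supported real matrix function, equal to $\Theta$ on a fixed large box $B_0$ around the origin. Take
\begin{equation}
f=\sum_x\Phi_{ab}(x)q_0^aq_x^b-\Theta_{ab}(\delta_{ab}+\kappa_{abc}q_0^c)\in\cC_2 .
\end{equation}
In $Lf$, the terms in which one gate changes both $q_0$ and $q_x$ cancel by charge conservation. Write $\partial_j^\pm$ for forward and backward differences. Summing the other terms by parts gives
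\begin{align}
Lf&=-\nabla_jU^j+\sum_x\big[\partial^+_j\Phi_{ab}(x)\,q_0^a\,\tau_xJ_b^j-\partial^-_j\Phi_{ab}(x)\,J_a^jq_x^b\big],\\
U^j&=\sum_x\Phi_{ab}(x-\be_j)J_a^jq_x^b-\Theta_{ab}\kappa_{abc}J_c^j .
\end{align}
We have $\av{U^j}_\rho=\Theta_{ab}(\partial\cJ_a^j/\partial\mu_b-\kappa_{abc}V^j_{cd}\rho_d)+O(\rho^2)$. By (\ref{ons}) and (\ref{rho}), the part of this linear in $\rho$ is $\Theta_{ab}H^j_{c,ab}\rho_c$. So $U^j-\Theta_{ab}H^j_{c,ab}q_0^c$ is a constant plus an element of $\cC_2$, and $h(\nabla_jU^j)=h(\gamma)$. Since $h(Lf)=0$,
\begin{equation}\label{bulk}
h(\gamma)=\sum_x\big[\partial^+_j\Phi_{ab}(x)\,h(q_{-x}^aJ_b^j)-\partial^-_j\Phi_{ab}(x)\,h(J_a^jq_x^b)\big].
\end{equation}

Write $J^j_a=V^j_{ab}q_0^b+\frac12H^j_{a,bc}q_0^bq_{\be_1}^c+r$, with $r\in\cC_3$. We estimate the three contributions using the kernels $F_2,F_3$ of $h$ from Appendix~\ref{app:kernel}, which have square-summable gradients.

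The $V$ terms pair $F_2(0,x)$ with a function whose Fourier transform is $\ii[\hat\Phi(p),V(p)]+O(p^2|\hat\Phi|)$. The $r$ terms pair $\partial\Phi$ with a square-summable function. The $H$ terms pair $\partial\Phi$ with $Y(\pm x)$, where $Y(x)=F_3(0,\be_1,x)$. Put $\ell(p)=\log(2+1/|p|)$. Since $\int\dd^2p'/(p^2+p'^2)\le C\ell(p)$, the Cauchy--Schwarz inequality gives $\int\dd^2p\,|\hat Y|^2/\ell<\infty$.

It follows that, for any real rapidly decaying $\Phi$ with $[\hat\Phi(p),V(p)]=0$,
\begin{equation}\label{hg}
|h(\gamma)|\le C\Big(\int\dd^2p\;p^2\ell(p)|\hat\Phi(p)|^2\Big)^{1/2}+C\max_{B_0}|\Phi-\Theta| .
\end{equation}
The last term is the cost of resetting $\Phi$ to $\Theta$ on $B_0$. Truncation at large $x$ is harmless because the kernels grow at most polynomially.

Any $\Theta$ can be written as $\Theta_0\mathbb 1+\lambda(n)$. Choose
\begin{equation}
\hat\Phi(p)=\chi(|p|)\,\big[\Theta_0\mathbb 1+2(n\cdot\hat p)\lambda(\hat p)\big],
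\end{equation}
where $\chi\ge0$ is smooth, is supported in $0<|p|<\epsilon$, and has unit average over the Brillouin zone. The bracket commutes with $V(p)=v\lambda(p)$, and its angular average is $\Theta$. The last term of (\ref{hg}) is therefore $O(\epsilon)$. The first can be made arbitrarily small, because $\int_{|p|<\epsilon}\dd^2p/(p^2\ell)$ diverges. This proves (\ref{claim}).

\subsection{Breakdown of diffusive damping}

At wave number $k$, $\gamma=\ii|k|\,b(\hat k)\cdot q_0+O(k^2)$, where (\ref{flux}) gives
\begin{equation}
b(\hat k)=2g_1\lambda(n)\hat k+4g_2\Theta_0\hat k .
\end{equation}
Let $z=k^2+\ii\omega$ with $\omega=O(k)$, and write $\gamma=Lf+r$. Then
\begin{equation}
(z-L)^{-1}\gamma=-f+(z-L)^{-1}(zf+r).
\end{equation}
Proposition~\ref{fd}(a) gives $\|zf\|_{-1,k}\to0$, and by (\ref{claim}) we can make $\|r\|_*$ as small as we like. So (\ref{energy}) gives $|k|\,\|(z-L)^{-1}\gamma\|_k\to0$, and hence
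\begin{equation}\label{over}
k^2\int_0^\infty\dd t\;\ee^{-zt}\,b(\hat k)^{\mathsf T}C(k,t)\longrightarrow0 .
\end{equation}

Suppose that $g_1$ or $g_2$ is nonzero. Fix $\hat k$ and choose $\Theta$ with $b\ne0$. Take an eigenvector $u$ of $V(\hat k)$ with $b\cdot u\neq0$, and choose $\omega$ so that $(\omega+V(k))u=0$. If (\ref{hydro}) held, (\ref{over}) would give $k^2b^{\mathsf T}(z+\ii V+D)^{-1}\to0$. But $(z+\ii V+D)u=k^2(1+D(\hat k))u$. Applying this row vector to $(1+D(\hat k))u$ gives $b\cdot u=0$, a contradiction. This proves Theorem~\ref{thm2}.

When $g_1\ne0$, the vector $b$ is arbitrary. Equation (\ref{over}) then says that the sound peaks are much lower than the height $k^{-2}$ that diffusive damping would give.

\section{Markov chains}\label{sec:chains}

\subsection{The chain of Qi, Guo and Lucas}

In the model of Ref.~\cite{QGL}, the edge from $x$ to $x+\be_a$ carries $s_{x,a}\in\{-4,\dots,4\}$. We group these three edges into a cell, take $\nu$ uniform, and set $q_x=\sum_as_{x,a}\be_a/\sqrt{10}$. We run the three gates in continuous time, at any positive rates.

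Gate A adds a common integer, uniform among those allowed, to the three edges of a triangle. Gate B resamples three neighboring parallel edges at fixed sum; its overlapping placements link all edges of a given orientation. Gate C swaps $s=s_{x,a}$ with $s'=s_{x+\be_a,a}$ at the rate $\gamma_C(|s|-|s'|)_+/8$.\footnote{Ref.~\cite{QGL} states the swap condition with absolute values but prints the probability with signed values. We use absolute values in both, which is the reading that gives a propagating wave. The signed reading is treated in the next subsection.}

Gates A and B are reversible, and the rate imbalance of Gate C telescopes, so (S) holds. For (E), note that Gate B can permute parallel edges and transfer one unit between them. After conjugating by permutations, these transfers and the $\pm1$ move of Gate A can be applied to any edges of $B$. Two configurations with equal $Q_B$ have orientation totals differing by $(c,c,c)$. Applying Gate A $|c|$ times makes the totals equal, and unit transfers then make the configurations equal.

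All three gates commute with $s\to-s$. Hence $g_1=g_2=0$, and \emph{the chain obeys (\ref{tri}), with Gaussian fluctuations}. Its dynamical exponent is exactly $2$, with no logarithmic correction.

The velocity is also exact. The flux along a line of edges is
\begin{equation}
\frac{\gamma_C}8\av{(|s|-|s'|)_+(s-s')}=\frac{\gamma_C}8\,\mathrm{Cov}(|s|,s).
\end{equation}
At zero density, $\av{|s|}=20/9$, $\av{s^2}=20/3$ and $\av{|s|^3}=200/9$. To first order, then, $\mathrm{Cov}(|s|,s)=\frac{200/27}{20/3}\av s=\frac{10}9\av s$, and $\av{s_a}=\frac23\sqrt{10}\,\be_a\cdot\rho$. Summing over orientations,
\begin{equation}
v=\frac{\gamma_C}8\cdot\frac{10}9\cdot\frac23\cdot\frac34=\frac{5\gamma_C}{72}.
\end{equation}

\subsection{Two unstable chains}

Suppose first that Gate C has the signed rate $\gamma_C(s-s')_+/8$. The flux along a line is then $\gamma_C\mathrm{Var}(s)/8$. This is even in the density, so $v=0$. Its curvature is proportional to the fourth cumulant of $s$, which is $-164/3$. By Theorem~\ref{thm2}, this chain is not diffusive.

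For an unstable chain with sound, put one of three colors on each site, with $q_x=\sqrt2\,\be_{\eta_x}$. Swap the sites $x$ and $x+\be_a$ at the rate $1+\beta\,\be_a\cdot(q_x-q_{x+\be_a})$, where $0<\beta<\sqrt2/3$. Assumption (S) holds by telescoping, and (E) holds because $Q_B$ fixes the number of sites of each color. Using $q^iq^j=\delta_{ij}+\lambda_{ijk}q^k/\sqrt2$, we find
\begin{equation}
\cJ_{ij}=3\beta\,\mathrm{Cov}_\rho(q^i,q^j)=3\beta\Big(\delta_{ij}+\frac{\lambda_{ijk}\rho_k}{\sqrt2}-\rho_i\rho_j\Big).
\end{equation}
This chain has the point group, the conserved charge and the ballistic term of Ref.~\cite{QGL}. Yet (\ref{hydro}) fails for every $\beta$ in this range.

\section{Discussion}

We have shown that the anomalous triangular fluid is the true long-wavelength limit of a class of Markov chains, and have identified that class among chains obeying (S) and (E). Membership is decided by two static numbers. The point group does not make them vanish, but charge conjugation does. This symmetry, which played no role in Ref.~\cite{QGL}, is what protects the fixed point studied there.

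Our results concern stationary fluctuations. The proof gives no closed form for $D_0$ and $D'$, and no rate of convergence in (\ref{hydro}). On the unstable side, it does not determine the logarithm that is expected to multiply $k^2$. We have also not addressed the quantization of the anomaly, or chains whose steady states are not product measures.

\appendix
\section{Fluctuation-dissipation equation in two dimensions}\label{app}

In this appendix we prove Proposition~\ref{fd}. When $H=0$, a slow mode can decay only into three or more others. The relative coordinates of three modes span four dimensions, where diffusion is transient, and this will control the infrared.

\subsection{Some useful facts}

Choose a real orthonormal basis of functions on $\Omega$, consisting of $1$, the $q^a$, and further functions $\zeta$. A \emph{monomial} $\sigma$ is a product of nonconstant basis functions on distinct sites, and may be empty. Its \emph{size} $|\sigma|$ is the number of sites. Its \emph{grade} $N(\sigma)$ counts each $q$ once and each $\zeta$ twice. The reason for this choice is that
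\begin{equation}\label{zeta}
\av\zeta_\rho=\tfrac12\av{\zeta q^aq^b}_0\,\rho_a\rho_b+O(\rho^3).
\end{equation}

Let $\cQ_B$ be the polynomials of degree at most two in $Q_B$, and $P_B$ the orthogonal projection onto them in $L^2(\Omega^B)$. A function on $B$ lies in $\cC_3$ exactly when it is orthogonal to $\cQ_B$. The function $Q^a_BQ^b_B-|B|\delta_{ab}-\kappa_{abc}Q^c_B$ has grade two, so $P_B$ commutes with the grade. The space $\cC_3$ contains all monomials of grade at least three. It is preserved under multiplication by a function with disjoint support.

A \emph{wave} of wave number $k$ is a linear functional $g$ on local functions with $g(\tau_xf)=\ee^{\ii k\cdot x}g(f)$. We call it local if $g=(u,\cdot)_k$ for a local $u$, and we write $g_n$ for its part of grade $n$. For a monomial $\sigma$ outside $B$, let $g[\sigma]\in L^2(\Omega^B)$ represent the functional $r\mapsto g(r\sigma)$. With $G^{\rm s}=(G+\tilde G)/2$, define
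\begin{equation}
\cE(g)=\sum_{\sigma\text{ outside }\Lambda}\big(g[\sigma],-G^{\rm s}g[\sigma]\big),\qquad
\cN_B(g)=\sum_{\sigma\text{ outside }B}\|(1-P_B)g[\sigma]\|^2=\sum_n\cN_B(g_n).
\end{equation}
For a local wave, $\cE(g)=\cE_k(u)$. The form $\cN_B$ increases with $B$.

We need two local estimates. Each compares two nonnegative forms on a finite-dimensional space, so it suffices to compare their kernels. First, (E) gives
\begin{equation}\label{poinc}
\sum_{\sigma\text{ outside }B}\|(1-E_B)g[\sigma]\|^2\le C_B\,\cE(g),
\end{equation}
where $E_B$ is the conditional expectation given $Q_B$. In particular, if $T_j$ exchanges the sites $0$ and $\be_j$, then
\begin{equation}\label{stir}
\sum_n\mathcal D_n\le C\cE(g),\qquad \mathcal D_n:=\sum_j\sum_{|\sigma|=n}|g(T_j\sigma)-g(\sigma)|^2 .
\end{equation}

Second, let $\Pi_B$ project onto monomials of size at least three. For all large $B$,
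\begin{equation}\label{loc}
\|(1-P_B)u\|^2\le C_B\big(\|(1-E_B)u\|^2+\|\Pi_Bu\|^2\big),\qquad u\in L^2(\Omega^B).
\end{equation}
Indeed, suppose that the right side vanishes. Then $u$ is permutation symmetric and has size at most two. So it is a polynomial $p$ of degree at most two in the occupation numbers $n_\omega$, $\omega\in\Omega$. Because the charges lie in a translated lattice, the space $Z=\{z:\sum z_\omega=0,\ \sum z_\omega q(\omega)=0\}$ has an integer basis. For $z$ in this basis, $p(n+z)-p(n)$ is affine, and it vanishes whenever $n$ and $n+z$ are both admissible. For large $B$, these points affinely span the hyperplane $\sum n_\omega=|B|$. Thus $p$ is constant along $Z$, which means that $u\in\cQ_B$.

\subsection{A three-body inequality}

\begin{lemma}\label{lem1}
For every finite $B$, every $k$ and every local wave $g$, we have $\sum_{n\ge1}n^{-1}\cN_B(g_n)\le C_B\,\cE(g)$.
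\end{lemma}

\begin{proof}
For distinct sites $x,y,z$, let $W_n(x,y,z)^2$ be the sum of $|g(\sigma)|^2$ over monomials of size $n$ that occupy all three. We may take $B$ large. By (\ref{poinc})--(\ref{loc}), it suffices to prove $W_n^2\le Cn\mathcal D_n$.

Order the sites lexicographically, $x<y<z$. Keep $y$ fixed, and move $x$ by steps $-\be_j$ and $z$ by steps $+\be_j$. The sites stay distinct, and the displacement follows a monotone path in $\mathbb Z_+^4$. Choose this path by a P\'olya urn, so that after $d$ steps it is uniform on the points at distance $d$; this flow is taken from Ref.~\cite{LP}. Each edge at distance $d$ is used with probability at most $C(1+d)^{-3}$. The squared probabilities of the edges with $R\le1+d<2R$ therefore sum to at most $CR^{-2}$.

Along one edge, the squared change of $W_n$ is at most $\sum|g(T\sigma)-g(\sigma)|^2$. Here $T$ is the exchange that makes the step, and $\sigma$ runs over monomials of size $n$ occupying the three current sites. Sum this over edges with $d<2R$, and translate the exchanged bond to the origin. The other two marked sites must be occupied by $\sigma$, and each lies in a region of $O(R^2)$ sites. So each term of $\mathcal D_n$ appears at most $C\min(n,R^2)^2$ times.

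Since $g$ is local, $W_n$ vanishes far along the path. The Cauchy--Schwarz inequality on each dyadic shell now gives
\begin{equation}
W_n\le C\sum_{R=1,2,4,\dots}\frac{\min(n,R^2)}R\,\mathcal D_n^{1/2}\le C(n\mathcal D_n)^{1/2}.\qedhere
\end{equation}
\end{proof}

Keeping only the term $\sigma=1$ in $\cN_B$ gives the first claim of Proposition~\ref{fd}(a).

\subsection{Comparison with free particles}\label{app:kernel}

Fix $n\ge2$. Constants in this subsection may depend on $n$. The \emph{kernel} $F=F_n$ of a wave $g$ is defined at distinct sites by
\begin{equation}
F_{a_1\dots a_n}(x_1,\dots,x_n)=g(q_{x_1}^{a_1}\cdots q_{x_n}^{a_n}).
\end{equation}
At other tuples we copy the value from a nearby tuple of distinct sites, by a translation-covariant rule. We then symmetrize over the pairs $(x_i,a_i)$. Norms are taken over tuples modulo translation, that is, over $\mathbb Z^{2n-2}$, and $\nabla F$ collects the differences in all $2n$ coordinates.

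Two nearby tuples of distinct sites are related by boundedly many nearest-neighbor exchanges, and $(T_j-1)u\in\cC_3$ for every $u$. So $\|\nabla F\|_2^2\le C\cN_B(g_n)$ for any $B\ni0,\be_1,\be_2$. For a local wave, $|F|$ has finite support. The Sobolev inequality in dimension $2n-2\ge4$ and Lemma~\ref{lem1} then give
\begin{equation}\label{sob}
\|F_n\|_4^2\le C\cE(g),\qquad n\ge3 .
\end{equation}

\begin{lemma}\label{lem2}
Let $h$ be a real linear functional on $\cC_3$ with $|h|\le\|\cdot\|_*$. Then any linear extension of $h$ to $\cC_2$ is translation invariant. It satisfies
\begin{equation}\label{tame}
\sum_{n\ge2}n^{-1}\cN_B(h_n)<\infty\ \text{ for all }B,\qquad F_n\in\ell^4\ \text{ for }n\ge3 .
\end{equation}
\end{lemma}

\begin{proof}
For $r\in\cC_3$ we have $\|\nabla_jr\|_{-1,k}\le C|k|$, so $h$ is translation invariant on $\cC_3$. Lemma~\ref{lem1} and (\ref{sob}) bound a weighted $\ell^2$ norm, or an $\ell^4$ norm, of the values of $g$ on a fixed list $r_i\in\cC_3$. They do so uniformly in $k$. Hence $\|\sum c_ir_i\|_*$ is bounded by a constant times the dual norm of $(c_i)$, and $h$ obeys the same bounds.

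Modulo $\cC_3$, the space $\cC_2$ is spanned by the $q_0^aq_x^b$, and these do not depend on $x\ne0$. So $h(\nabla_j(q_0^aq_x^b))$ is independent of $x$. For large $x$, it equals $h(q_x^b\nabla_jq_0^a)+h(q^a_{-\be_j}\nabla_jq^b_x)$, which is square summable in $x$. It therefore vanishes.
\end{proof}

Every such $h$ thus vanishes on $\nabla_j\cC_2$. By the Hahn--Banach theorem, $\|\nabla_jf\|_*=0$ for $f\in\cC_2$, which completes Proposition~\ref{fd}(a).

From now on all waves are real and have $k=0$. Their $\ell^2$ product $(\cdot,\cdot)$ is the sum over monomials modulo translation, and the local waves are the finitely supported ones. Let $h$ obey (\ref{tame}), and let $F=F_n$ be its kernel. Since $\nabla F\in\ell^2$, there is a Fourier transform with $|p|\hat F\in L^2$ that reproduces $\nabla F$. For $n\ge3$, $\hat F$ is integrable. It then reproduces $F$ itself, because $F\in\ell^4$ excludes an additive constant.

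Let $F^>$ be the part of $F$ with $|p|>\epsilon$, where $|p|^2=\sum_{i=1}^n|p_i|^2$ and $\sum_ip_i=0$. Put $F^<=F-F^>$ and $\delta_\epsilon=\|\nabla F^<\|_2$, so that $\delta_\epsilon\to0$ as $\epsilon\to0$. Let $\mathcal P$ and $\mathcal T$ be the sets of tuples in which two, respectively three, points lie within a bounded distance. The bound may change from line to line. These sets are finite unions of lattice planes of codimension two and four. The Cauchy--Schwarz inequality in the transverse momenta gives
\begin{equation}\label{bern}
\|F^>\|_2\le C/\epsilon,\qquad \|\nabla F^<\|_{\ell^2(\mathcal P)}+\|F^<\|_{\ell^2(\mathcal T)}\le C\epsilon\,\delta_\epsilon ,
\end{equation}
since $\int_{|p|<\epsilon}\dd^2p$ and $\int_{|p|<\epsilon}\dd^4p/p^2$ are both of order $\epsilon^2$.

Conversely, any symmetric translation-invariant $F'$ defines a wave $RF'$ of grade $n$. To evaluate it on a monomial, replace each factor $\zeta_x$ by two particles at $x$, with indices contracted against $\frac12\av{\zeta q^aq^b}_0$, and read off $F'$. This map has two properties.

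First, $h_n-RF\in\ell^2$. To see this, replace each $\zeta_x$ in turn by $\frac12\av{\zeta q^aq^b}_0\,q_x^aq_y^b$, with $y$ a vacant site nearby. By (\ref{zeta}), each replacement differs from $\zeta_x$ by an element of $\cC_3$, so the change in $h$ is square summable. The final value differs from $RF$ by gradients of $F$.

Second, let $r\in\cC_3$ be homogeneous and supported in $B$, and let $\sigma$ lie outside $B$. Then
\begin{equation}\label{R}
|RF'(r\sigma)|\le C_r\sum_{\text{nearby tuples}}\big(|\nabla F'|+1_{\mathcal T}|F'|\big).
\end{equation}
If $r$ has grade at least three, all the tuples involved lie in $\mathcal T$. Otherwise, move the particles of $r$ to a common site, at the cost of gradients of $F'$. What remains is proportional to the Taylor coefficient of $\av r_\rho$ whose order is the grade of $r$, and this vanishes.

\subsection{The ballistic term}

Write $L=S+A$, where $S$ and $A$ are the sums of translates of $G^{\rm s}$ and $K=(G-\tilde G)/2$. Let $K_s$ and $A_s$ be the parts that raise the grade by $s$; only finitely many $s$ occur. Since $A$ is antisymmetric, $A_s^*=-A_{-s}$. Since $K$ annihilates the graded space $\cQ_\Lambda$, so does each $K_s$. The operator $A_0$ contains the ballistic term, and it acts on waves by $A_0g=-g\circ A_0$.

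\begin{lemma}\label{lem3}
Let $h$ obey (\ref{tame}), and let $n\ge2$. Then $A_0h_n\in\ell^2$. There are waves $f_n^\epsilon\in\ell^2$ of grade $n$ such that, as $\epsilon\to0$, $\cN_B(f_n^\epsilon-h_n)\to0$ for every $B$, and $(A_0h_n,f_n^\epsilon)\to0$.
\end{lemma}

\begin{proof}
By antisymmetry, $(A_0g)(\sigma)=\sum_xg(\tau_xK_0^*\tau_{-x}\sigma)$. Only gates that meet $\sigma$ contribute, and the range of $K_0^*$ lies in $\cC_3$. Hence $\|A_0g\|_2^2\le C_n\cN_\Lambda(g)$ in grade $n$. This shows that $A_0h_n\in\ell^2$, and that $A_0$ is a bounded antisymmetric operator on $\ell^2$ in this grade.

Take $f_n^\epsilon=h_n-RF^<=(h_n-RF)+RF^>$. Its $\ell^2$ norm is at most $C/\epsilon$. By (\ref{bern}) and (\ref{R}), $\cN_B(RF^<)\le C\delta_\epsilon^2\to0$. Antisymmetry gives
\begin{equation}\label{A0}
(A_0h_n,f_n^\epsilon)=(A_0RF^<,f_n^\epsilon).
\end{equation}
Call a monomial dilute if it has no factor $\zeta$ and its sites are more than $3\,\mathrm{diam}\,\Lambda$ apart. On the other monomials, (\ref{bern}) and (\ref{R}) bound the $\ell^2$ norm of $A_0RF^<$ by $C\epsilon\delta_\epsilon$. They therefore contribute $O(\delta_\epsilon)$ to (\ref{A0}).

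On dilute monomials, $f_n^\epsilon=F^>$ and each gate meets at most one particle. So there $A_0RF^<=\mathcal BF^<$, where $\mathcal B$ is a sum of one-particle convolution operators that annihilate constants. Thus $\mathcal BF^<$ is a finite combination of translates of $\nabla F^<$. The sum of $\mathcal BF^<\cdot F^>$ over all tuples vanishes, because the two factors have disjoint Fourier supports. The non-dilute tuples contribute $O(\delta_\epsilon)$ to that sum, by (\ref{bern}). So the dilute part of (\ref{A0}) is also $O(\delta_\epsilon)$.
\end{proof}

\subsection{Terms that change the grade}

For $s\ge1$, and with one of the waves $h,f$ local, consider the finite sum
\begin{equation}
a_s(h,f)=\sum_{\sigma\text{ outside }\Lambda}\big(h[\sigma],K_sf[\sigma]\big).
\end{equation}
It equals $h(A_sf)$ if $f$ is local, and $-f(A_{-s}h)$ if $h$ is local. The next lemma is the only place in this appendix where $H=0$ is needed directly.

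\begin{lemma}\label{lem4}
If $H=0$, then $a_s$ is a finite sum of forms $\sum_{\sigma\text{ outside }B}h(r\sigma)f(r'\sigma)$, with $r,r'\in\cC_3$ supported in a fixed box $B$. It therefore extends to all waves with finite $\cN_B$, and
\begin{equation}
|a_s(h_{n+s},f_n)|\le C\,\cN_B(h_{n+s})^{1/2}\cN_B(f_n)^{1/2},
\end{equation}
with $C$ independent of $n$.
\end{lemma}

\begin{proof}
The part $(1-P_\Lambda)K_s=(1-P_\Lambda)K_s(1-P_\Lambda)$ already has this form. The remainder $P_\Lambda K_s$ vanishes unless $s=1$, and then it acts only on grade one.

Put $u_y^a=P_\Lambda K_1q_y^a$. Up to $O(\rho^3)$, $\av{u_y^a}_\rho$ is the quadratic part of $\av{Kq_y^a}_\rho$. Charge conservation gives $\sum_yu_y^a=0$. Also $\sum_yy_j\av{Kq_y^a}_\rho=\cJ_a^j(\rho)$, so $H=0$ puts $\sum_yy_ju_y^a$ in $\cQ_\Lambda\cap\cC_3=\{0\}$. The remainder is thus a finite sum of forms
\begin{equation}
\sum_{\sigma\text{ outside }\Lambda}h(u\sigma)f(w\sigma),\qquad w=\sum_yc_yq_y^a,\quad\sum_yc_y=0,\quad\sum_yy\,c_y=0,
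\end{equation}
with $u$ of grade two.

Write $c$ as the divergence of a field on the bonds of $\Lambda$. Each component of this field sums to zero, because the first moments of $c$ vanish. Hence $w=\sum_j(\tau_{\be_j}-1)w_j$, where $w_j\in\cC_3$, and both $w_j$ and $\tau_{\be_j}w_j$ are supported in $\Lambda$. Translating the first term, the $j$th contribution becomes
\begin{equation}
\sum_{\sigma\text{ outside }\Lambda-\be_j}h\big((\tau_{-\be_j}u)\sigma\big)f(w_j\sigma)-\sum_{\sigma\text{ outside }\Lambda}h(u\sigma)f(w_j\sigma).
\end{equation}
If $\sigma$ avoids both boxes, the two terms combine, and $\tau_{-\be_j}u-u\in\cC_3$. Otherwise $\sigma$ has a factor in one of the boxes. Its product with $u$ or $\tau_{-\be_j}u$ has grade at least three, and so lies in $\cC_3$.
\end{proof}

\subsection{Removing the cutoff}

We now prove Proposition~\ref{fd}(b). A closed subspace plus a finite-dimensional one is closed. So it suffices to show that $L\cC_2$ and the $\nabla_lq_0^b$ together span a dense subspace of $\cC_3$.

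Let $h$ obey $|h|\le\|\cdot\|_*$ and vanish on this span. By Lemma~\ref{lem2}, it extends to a wave that obeys (\ref{tame}) and has $h_0=h_1=0$. We must show that $h$ vanishes on $\cC_3$. For a local $f$ with grades at least two, $h(Lf)=0$ reads
\begin{equation}\label{weak}
\cE(h,f)=-\sum_n(A_0h_n,f_n)+\sum_{s\ge1}\sum_n\big[a_s(h_{n+s},f_n)-a_s(f_{n+s},h_n)\big],
\end{equation}
where $\cE(\cdot,\cdot)$ is the bilinear form of $\cE$. Since $G^{\rm s}=(1-P_\Lambda)G^{\rm s}(1-P_\Lambda)$, this form is bounded by $\cN_\Lambda$. It couples only grades that differ by a bounded amount. Every term in (\ref{weak}) is therefore continuous in $f\in\ell^2$ at bounded grade.

Let $\vartheta_n=\min\{1,(2-n/n_0)_+\}$. Insert $f=\sum_n\vartheta_nf_n^\epsilon$ and let $\epsilon\to0$. By Lemma~\ref{lem3} the ballistic term drops out, and Lemma~\ref{lem4} gives
\begin{equation}\label{tail}
\Big|\cE\Big(h,\sum_n\vartheta_nh_n\Big)\Big|=\Big|\sum_{s,n}(\vartheta_n-\vartheta_{n+s})\,a_s(h_{n+s},h_n)\Big|
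\le\frac C{n_0}\sum_{n=n_0-C}^{2n_0+C}\cN_B(h_n).
\end{equation}
On the left side, we may replace $\vartheta$ of the total grade by $\vartheta$ of the grade outside $\Lambda$. The two differ by $O(1/n_0)$, only in the same range of grades, and both commute with $P_\Lambda$. So the replacement costs another error of the form (\ref{tail}). By (\ref{tame}), these errors vanish as $n_0\to\infty$; this is where the linear dependence on $n$ in Lemma~\ref{lem1} is needed. Thus
\begin{equation}
\sum_{\sigma\text{ outside }\Lambda}\vartheta_{N(\sigma)}\big(h[\sigma],-G^{\rm s}h[\sigma]\big)\longrightarrow0 .
\end{equation}
Every term is nonnegative, so $\cE(h)=0$.

By (\ref{stir}), $h$ is invariant under exchanges of sites. For $n\ge3$ its kernel is then constant and in $\ell^4$, hence zero. It follows that $h_n=h_n-RF_n\in\ell^2$. A monomial of grade at least three occupies at least two sites, so exchanges carry it to infinitely many translation classes. Hence $h_n=0$ for $n\ge3$. Now (\ref{poinc}) and (\ref{loc}) give $\cN_B(h)=0$ for every $B$. So $h$ vanishes on $\cC_3$, and the Hahn--Banach theorem completes the proof.

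\end{document}
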